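\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Trace Class Perturbations of Normal Operators]{Trace Class Perturbations of Normal Operators:\\ Invariant Subspaces and the Cauchy Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a normal operator on a complex Hilbert space, and let $K$ be of trace class. Then $N+K$ has a nontrivial hyperinvariant subspace, unless it is a scalar. The case of diagonal $N$ and rank one $K$ answers a question of Pearcy. If $N$ is only subnormal, then $N+K$ has a nontrivial invariant subspace. The proof combines a duality argument, which yields an approximate analytic inverse of the perturbation matrix, with a maximum principle drawn from the non-homogeneous theory of the Cauchy transform. For normal $N$ we find spectral vectors near every point of the essential spectrum, and this fails in every Schatten class larger than the trace class.
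\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a finite measure $\nu$ on the plane, with values in a Hilbert space, set
\[
\widehat\nu(z):=\int\frac{d\nu(t)}{t-z}.
\]
Let $\sigma$ be a compactly supported weight, let $N$ be multiplication by $t$ on $L^2(\sigma)$, and consider the rank one perturbation $T=N+\ip{\cdot}{v}u$. If a bounded map $V:L^2(\sigma)\to L^2(w)$ carries $T$ to multiplication by $z$, then $Vf=-(Vu)\cdot\widehat{f\bar v\sigma}$ off the support of $f$. So diagonalizing $T$ requires a \emph{two weight inequality} for the Cauchy transform. This is one of the origins of the two weight problem \cite{NT,LT}, which on the line was solved by Lacey--Sawyer--Shen--Uriarte-Tuero \cite{LSSU}, Lacey \cite{L} and Hyt\"onen \cite{H}. See \cite{LSSW} for the case of one weight on a curve.

Two weight inequalities can fail, and $T$ need not be similar to a normal operator, even when $N$ is unitary \cite{NT}. The basic question is then whether any spectral theory survives for \emph{all} such perturbations. In its weakest form, it asks if $T$ has an invariant subspace. For diagonal $N$ this is a question of Pearcy \cite{P} from the 1970s, and the theorem below answers it.

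Hilbert spaces on which operators act are complex, separable and infinite dimensional. We write $\fS_p$ for the Schatten classes. A closed subspace is \emph{hyperinvariant} for $T$ if it is invariant under every bounded operator that commutes with $T$.

\begin{theorem}\label{t:main}
Let $N$ be a bounded normal operator and $K\in\fS_1$. If $N+K$ is not a multiple of the identity, then it has a nontrivial hyperinvariant subspace.
\end{theorem}

The subspaces come from \emph{spectral vectors}. For $a\in\mathbb C$ and $r>0$, set
\begin{equation}\label{e:X}
\cX_T(a,r):=\Bigl\{x\;:\;\sum_{j\ge0}r^{-2j}\norm{(T-a)^jx}^2<\infty\Bigr\}.
\end{equation}
The next result is the core of the paper. Recall that an operator is \emph{subnormal} if it is the restriction of a normal operator to an invariant subspace.

\begin{theorem}\label{t:local}
Let $S$ be subnormal, $K\in\fS_1$, and $T=S+K$. If $T-a$ is not onto, then $\cX_{T^*}(\bar a,r)\ne\{0\}$ for all $r>0$. If $S$ is normal and $a$ is in its essential spectrum, then both $\cX_T(a,r)$ and $\cX_{T^*}(\bar a,r)$ are nonzero for all $r>0$.
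\end{theorem}

It also leads to a perturbed form of Scott Brown's theorem \cite{Brown}, which is the case $K=0$ below.

\begin{theorem}\label{t:sub}
If $S$ is subnormal and $K\in\fS_1$, then $S+K$ has a nontrivial invariant subspace.
\end{theorem}

Beyond the trace class, Theorem~\ref{t:local} is false, although much more is true for almost every coupling constant. An operator $T$ is \emph{decomposable} if for every open cover $U_1,U_2$ of $\mathbb C$, the space is the sum of two closed invariant subspaces on which $T$ has spectrum in $U_1$ and in $U_2$, respectively.

\begin{theorem}\label{t:beyond}
\begin{enumerate}
\item Let $N$ be normal and $K\in\fS_p$, with $1\le p<2$. For almost every $\lambda\in\mathbb C$, the operator $N+\lambda K$ is decomposable, and is either a scalar or has a nontrivial hyperinvariant subspace.
\item Let $N$ be diagonal, with eigenvalues forming a dense subset of the open unit disc $\mathbb D$, and let $1<p<\infty$. For all $K$ in a residual subset of $\fS_p$, the operator $T=N+K$ satisfies $\cX_T(a,r)=\cX_{T^*}(\bar a,r)=\{0\}$ whenever $\abs a+r<1$.
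\end{enumerate}
\end{theorem}

Part (2) does not produce an operator without invariant subspaces. We leave open whether Theorem~\ref{t:main} holds for all $K\in\fS_p$ when $p>1$.

Theorem~\ref{t:main} is classical when the spectrum of $N$ lies on a smooth curve, and then it holds in all Schatten classes; see Macaev \cite{M} and \cite[Chapter 6]{RR}. For general spectrum, the earlier results known to us need extra hypotheses, even in rank one. Let $N$ be diagonal, and let $(u_n)$, $(v_n)$ be the coordinates of $u$ and $v$. Foias--Jung--Ko--Pearcy \cite{FJKP} treated coordinates in $\ell^{2/3}$, and Fang--Xia \cite{FX} coordinates in $\ell^1$. Gallardo-Guti\'errez and Gonz\'alez-Do\~na \cite{GG1,GG2} reached the condition that $\sum\abs{u_n}^2\log(1/\abs{u_n})$ and the same sum for $v$ be finite, and they have related results for trace class perturbations \cite{GG3}. Putinar--Yakubovich \cite{PY} treat finite rank perturbations under regularity assumptions on the spectral measure. The common method is to integrate the resolvent along a curve which cuts the spectrum, and the hypotheses provide such a curve.

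Our argument looks for no such curve. It has two steps. First, if there are no spectral vectors in a disc, then the equation $(T-z)g(z)=x$ has approximate polynomial solutions there. This duality goes back to Bishop \cite{Bishop}; see also \cite{EP}. We apply it to the columns of the perturbation itself. The result is that the perturbation matrix has a bounded inverse off a small set, and this appears to be the new point. Second, the small set is harmless. A polynomial that is large at a point is large on a long continuum. By Tolsa's theorem \cite{T03}, that continuum carries a measure for which the weak type inequality of Nazarov--Treil--Volberg \cite{NTV} applies.

The second step is a vector valued variant of an idea from Thomson's theorem on bounded point evaluations \cite{Th}, in the form given to it with analytic capacity by Brennan \cite{Br} and Aleman--Richter--Sundberg \cite{ARS}. The argument of \S\ref{s:bpe} follows their strategy. In \S\ref{s:beyond}, the averaging over $\lambda$ is in the spirit of Simon--Wolff \cite{SW}, and the counterexample uses the gradual exchange technique of Berg \cite{Berg}.

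\section{Spectral Vectors and Cauchy Transforms}

We write $D(a,r)$ for the open disc, and $d^2z$ for area, to which `almost every' refers. For a polynomial or power series $h=\sum z^jh_j$ with values in a Hilbert space, $\norm h_{H^2}^2=\sum\norm{h_j}^2$. All our classes of operators are stable under $T\mapsto(T-a)/r$, so a given disc can be taken to be $\mathbb D$.

\subsection{Spectral Vectors}

\begin{lemma}\label{l:X}
Let $T$ be a bounded operator on $\cH$.
\begin{enumerate}
\item The closure of $\cX_T(a,r)$ is hyperinvariant for $T$.
\item If $\abs{a-a'}+r<r'$, then $\cX_T(a,r)\subset\cX_T(a',r')$.
\item If $\abs{a-b}>2r$, then $\cX_T(a,r)\perp\cX_{T^*}(\bar b,r)$.
\item In $H^2(\cH)$, the orthogonal complement of $\{(T-z)g: g\text{ a polynomial}\}$ consists of the series $\sum z^jT^{*j}y$ with $y\in\cX_{T^*}(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is clear, and the second follows from the binomial theorem. For the third, take $x$ and $y$ in the two spaces, and expand $(b-a)^n=((T-a)-(T-b))^n$ to get
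\[
\abs{b-a}^n\abs{\ip xy}\le\sum_{j}\binom nj\norm{(T-a)^jx}\,\norm{(T^*-\bar b)^{n-j}y}\lesssim(2r)^n .
\]
For the last, $\sum z^jy_j$ is orthogonal to $(T-z)z^jx$ for all $j$ and $x$ if and only if $y_{j+1}=T^*y_j$ for all $j$.
\end{proof}

\subsection{The Perturbation Matrix}\label{s:matrix}

Let $N$ be normal on $\cK$, with spectral measure $E$. Let $\cH\subset\cK$ be invariant for $N$, and $S=N|_{\cH}$. The normal case is $\cH=\cK$. Factor the trace class operator $K$ on $\cH$ as $K=AB^*$, where $A,B:\ell^2\to\cH$ are Hilbert--Schmidt. By adding columns to $A$, and zero columns to $B$, we arrange that \emph{$A$ has dense range in $\cH$}. Put $T=S+AB^*$.

Let $X$ and $Y$ be Hilbert--Schmidt maps into $\cK$. A vector is regarded as a map defined on $\mathbb C$. Since $\norm{Y^*E(\Delta)X}_2\le\norm{E(\Delta)Y}_2\norm{E(\Delta)X}_2$, the measure $Y^*E(\cdot)X$ takes values in the Hilbert space $\fS_2$, and has total variation at most $\norm X_2\norm Y_2$. Its Cauchy transform
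\[
G_{Y,X}(z):=\int\frac{Y^*\,dE(t)\,X}{t-z}
\]
converges absolutely almost everywhere. It stands in for $Y^*(N-z)^{-1}X$. For bounded sets $Z$, we have
\begin{gather}
\int_Z\norm{G_{Y,X}}_2\,d^2z\le C_Z\norm X_2\norm Y_2,\label{e:L1}\\
G_{Y,NX}(z)-zG_{Y,X}(z)=Y^*X\qquad\text{a.e.}\label{e:res}
\end{gather}
If $X=\sum z^jX_j$ is a polynomial, set $G_{Y,X}(z)=\sum z^jG_{Y,X_j}(z)$. Then \eqref{e:res} says that $G_{Y,(N-z)X}=Y^*X(z)$. The \emph{perturbation matrix} is
\[
F(z):=I+G_{B,A}(z).
\]
It is a compact perturbation of the identity on $\ell^2$.

Let $g$ be a polynomial with values in $\cH$, or in $\fS_2(\ell^2,\cH)$, and put $h=(T-z)g$. Then $(N-z)g=h-AB^*g$, and so, almost everywhere,
\begin{equation}\label{e:Y}
Y^*g=G_{Y,h}-G_{Y,A}B^*g .
\end{equation}
The choice $Y=B$ gives the identity on which the proof rests:
\begin{equation}\label{e:key}
F(z)\,B^*g(z)=G_{B,h}(z),\qquad h=(T-z)g .
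\end{equation}

\subsection{Admissible Measures}

Below, $C_0$ is an absolute constant, fixed in \S\ref{s:max}, and $\norm\nu$ is total variation.

\begin{definition}\label{d:adm}
A probability measure $m$ on $D(a,r)$ is \emph{admissible} for this disc if it is absolutely continuous with respect to area, and
\begin{equation}\label{e:adm}
\int\norm{\widehat\nu}^{1/2}\,dm\le C_0\bigl(\norm\nu/r\bigr)^{1/2}
\end{equation}
for all measures $\nu$ of finite variation with values in a separable Hilbert space.
\end{definition}

\begin{theorem}[Maximum Principle]\label{t:max}
Let $k$ be a polynomial with values in a Hilbert space, and $\lambda\ge0$. Suppose that $m\{\norm k\le\lambda\}>0$ for every $m$ admissible for $D(a,r)$. Then $\norm{k(z)}\le\lambda$ for $\abs{z-a}\le r/2$.
\end{theorem}

The proof is given in \S\ref{s:max}.

\section{The Reduction to a Local Estimate}\label{s:local}

We keep the notation of \S\ref{s:matrix}. The \emph{local estimate} is the inequality
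\begin{equation}\label{e:local}
\sup_{\abs z\le1/4}\norm{B^*g(z)}\le\mathcal L\,\norm{(T-z)g}_{H^2},
\end{equation}
for some finite $\mathcal L$ and all polynomials $g$ with values in $\cH$. The next lemma only needs $A$ and $B$ to be bounded.

\begin{lemma}\label{l:reduce}
If \eqref{e:local} holds, then for all polynomials $g$,
\begin{equation}\label{e:beta}
\sup_{\abs z\le1/16}\norm{g(z)}\lesssim\norm{(T-z)g}_{H^2}.
\end{equation}
If in addition $\cX_{T^*}(0,1)=\{0\}$, then $T$ is onto.
\end{lemma}

\begin{proof}
Let $P=E(\{\abs t\le1/8\})$. On the circle $\abs z=1/4$ we have $\norm{Pg}\le8\norm{(N-z)g}$, and the classical maximum principle bounds $Pg$ inside. For $\abs z\le1/16$, we have $\norm{(I-P)g}\le16\norm{(N-z)g}$. Hence
\[
\sup_{\abs z\le1/16}\norm g\le24\sup_{\abs z\le1/4}\norm{(T-z)g-AB^*g},
\]
and \eqref{e:beta} follows from \eqref{e:local}.

Now let $\cX_{T^*}(0,1)=\{0\}$ and $x\in\cH$. By Lemma~\ref{l:X}(4), there are polynomials $g_n$ with $(T-z)g_n\to x$ in $H^2(\cH)$. Evaluating at zero, $Tg_n(0)\to x$. By \eqref{e:beta}, applied to differences, $g_n(0)$ converges. So $x$ is in the range of $T$.
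\end{proof}

The main point is that the absence of spectral vectors itself implies the local estimate.

\begin{lemma}\label{l:core}
If $\cX_{T^*}(0,1)=\{0\}$, then \eqref{e:local} holds.
\end{lemma}

\begin{proof}
Throughout, $m$ is any measure admissible for $D(0,1/2)$, and no constant depends on $m$. For a polynomial $h$ with values in $\cH$ or in $\fS_2(\ell^2,\cH)$, \eqref{e:adm} gives
\[
\int\norm{G_{B,h}}^{1/2}dm\le\sum_j2^{-j/2}C_0\bigl(2\norm B_2\norm{h_j}\bigr)^{1/2}\lesssim\norm h_{H^2}^{1/2}.
\]
So there is a constant $C_1$, depending only on $\norm B_2$, with
\begin{equation}\label{e:cheb}
m\bigl\{\norm{G_{B,h}}>C_1\norm h_{H^2}\bigr\}\le\tfrac14 .
\end{equation}

By hypothesis and Lemma~\ref{l:X}(4), each column of $A$ is a limit in $H^2(\cH)$ of functions $(T-z)g$. Approximate finitely many columns in this way, and the others by zero. As $A$ is Hilbert--Schmidt, we obtain a polynomial $\mathbf g$ with values in $\fS_2(\ell^2,\cH)$ for which
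\[
\mathbf h:=A-(T-z)\mathbf g\qquad\text{satisfies}\qquad C_1\norm{\mathbf h}_{H^2}\le\tfrac12 .
\]
Fix $\mathbf g$. By \eqref{e:key}, $FB^*\mathbf g=G_{B,A}-G_{B,\mathbf h}$, that is,
\begin{equation}\label{e:inverse}
F\cdot(I-B^*\mathbf g)=I+G_{B,\mathbf h}\qquad\text{a.e.}
\end{equation}
Let $\Omega$ be the subset of $D(0,1/2)$ on which \eqref{e:inverse} holds and $\norm{G_{B,\mathbf h}}_2\le1/2$. Then $m(\Omega)\ge3/4$, by \eqref{e:cheb}. For $z\in\Omega$, the operator $F(z)$ is onto. It is Fredholm of index zero, so it is invertible, and
\[
\norm{F(z)^{-1}}\le M:=2\sup_{\abs\zeta\le1/2}\norm{I-B^*\mathbf g(\zeta)}<\infty .
\]

Now take any polynomial $g$ with values in $\cH$, and $h=(T-z)g$. By \eqref{e:key}, $\norm{B^*g}\le M\norm{G_{B,h}}$ almost everywhere on $\Omega$. A second use of \eqref{e:cheb} shows that
\[
m\bigl\{\norm{B^*g}\le MC_1\norm h_{H^2}\bigr\}\ge\tfrac12 .
\]
This holds for every admissible $m$. Theorem~\ref{t:max} gives \eqref{e:local}, with $\mathcal L=MC_1$.
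\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Normalize $a=0$ and $r=1$. If $\cX_{T^*}(0,1)=\{0\}$, then $T$ is onto, by the two lemmas. This is the first assertion.

Let $S$ be normal, with $a$ in its essential spectrum. There is an orthonormal sequence on which both $S-a$ and $S^*-\bar a$ tend to zero. Since $K$ is compact, neither $T-a$ nor $T^*-\bar a$ is bounded below, and so neither is onto. Apply the first assertion to $T$, and to $T^*=S^*+K^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $T=N+K$. If the essential spectrum of $N$ is a single point $a$, then $T-a$ is compact and nonzero, and Lomonosov's theorem \cite{Lom} provides a nontrivial hyperinvariant subspace. Otherwise, take distinct points $a,b$ of the essential spectrum, and $r<\abs{a-b}/2$. The spaces $\cX_T(a,r)$ and $\cX_{T^*}(\bar b,r)$ are nonzero by Theorem~\ref{t:local}, and orthogonal by Lemma~\ref{l:X}(3). The closure of the first is the required subspace.
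\end{proof}

\section{Continua and the Maximum Principle}\label{s:max}

Write $\mathcal C_\epsilon\nu(z)=\int_{\abs{t-z}>\epsilon}(t-z)^{-1}d\nu(t)$, and let $\gamma$ denote analytic capacity. We use three known facts, in which all constants are absolute.
\begin{enumerate}
\item A continuum $\Gamma$ has $\gamma(\Gamma)\ge\frac14\operatorname{diam}\Gamma$. See \cite[Chapter 1]{Tbook}.
\item A compact set $\Gamma$ supports a positive measure $m_0$ with $m_0(\Gamma)\ge c\,\gamma(\Gamma)$, such that $m_0(D(z,s))\le s$ for all discs, and the operators $f\mapsto\mathcal C_\epsilon(fm_0)$ have norm at most one on $L^2(m_0)$. This is Tolsa's theorem \cite{T03}; see \cite[Theorems 4.14 and 6.1]{Tbook}.
\item For such $m_0$, all finite complex measures $\nu$, and all $\epsilon,s>0$, one has $m_0\{\abs{\mathcal C_\epsilon\nu}>s\}\le C\norm\nu/s$. See \cite{NTV} and \cite[Theorem 2.16]{Tbook}.
\end{enumerate}

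\begin{proof}[Proof of Theorem~\ref{t:max}]
Suppose that $\norm{k(z_0)}>\lambda$, where $\abs{z_0-a}\le r/2$. We construct an admissible measure supported in $\{\norm k>\lambda\}$, which contradicts the hypothesis.

Choose a unit vector $e$ so that $q=\ip ke$ has $\abs{q(z_0)}>\lambda$. The component of the open set $\{\abs q>\lambda\}$ that contains $z_0$ is unbounded, by the classical maximum principle. So it contains a polygonal arc $\Gamma\subset\overline{D(a,3r/4)}$ of diameter at least $r/4$. Take $m_0$ on $\Gamma$ as in (2). Then $m_0(\Gamma)\gtrsim r$, by (1). Put $m_1=m_0/m_0(\Gamma)$. By (3) and Kolmogorov's inequality,
\begin{equation}\label{e:kol}
\int\abs{\mathcal C_\epsilon\nu}^{1/2}\,dm_1\lesssim\bigl(\norm\nu/r\bigr)^{1/2}
\end{equation}
for all finite complex measures $\nu$.

Inequality \eqref{e:kol} also holds for translates of $m_1$, hence for their averages. Let $m$ be the convolution of $m_1$ with normalized area on $D(0,\delta)$. For small $\delta$, it is supported in $D(a,r)\cap\{\abs q>\lambda\}$. It is absolutely continuous, so $\mathcal C_\epsilon\nu\to\widehat\nu$ at $m$-almost every point. Fatou's lemma gives \eqref{e:adm} for scalar $\nu$.

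The vector case is the Marcinkiewicz--Zygmund argument. Let $\nu$ take values in $\mathbb C^n$, and let $\omega$ be a standard complex Gaussian vector in $\mathbb C^n$. There is an absolute $c>0$ with $\mathbb E\abs{\ip v\omega}^{1/2}=c\norm v^{1/2}$ for all $v$. Writing $d\nu=\phi\,d\abs\nu$ with $\norm\phi=1$, we see that the scalar measure $\ip\nu\omega$ has expected total variation at most $\norm\nu$. Therefore
\[
c\int\norm{\widehat\nu}^{1/2}dm=\mathbb E\int\abs{\ip{\widehat\nu}{\omega}}^{1/2}dm
\lesssim\mathbb E\bigl(\norm{\ip\nu\omega}/r\bigr)^{1/2}\le\bigl(\norm\nu/r\bigr)^{1/2}.
\]
The constant does not depend on $n$, and we call it $C_0$. Monotone convergence over finite dimensional projections gives the general case.
\end{proof}

We will also need a continuity property of Cauchy transforms.

\begin{lemma}\label{l:cont}
Let $\nu$ be as in Definition~\ref{d:adm}, with $\int\abs{t-a}^{-1}d\abs\nu<\infty$. Then $\int\norm{\widehat\nu(z)-\widehat\nu(a)}^{1/2}dm(z)\to0$ as $r\to0$, uniformly over $m$ admissible for $D(a,r)$.
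\end{lemma}

\begin{proof}
The measure $\mu=(t-a)^{-1}\nu$ is finite, has no mass at $a$, and $\widehat\nu(z)-\widehat\nu(a)=(z-a)\widehat\mu(z)$ almost everywhere. Split $\mu$ into its parts on $D(a,\delta)$ and off it. Apply \eqref{e:adm} to the first part, and the trivial bound to the second. For $r<\delta/2$, the integral is at most
\[
C_0\abs\mu(D(a,\delta))^{1/2}+\bigl(2r\norm\mu/\delta\bigr)^{1/2}.
\]
Choose $\delta$ small, and then $r$.
\end{proof}

\section{Subnormal Operators}\label{s:sub}

We prove Theorem~\ref{t:sub}, in the notation of \S\ref{s:matrix}. By Theorem~\ref{t:main}, we can assume that $S$ is not normal. Let $Y:\ell^2\to\cK\ominus\cH$ be Hilbert--Schmidt with dense range, and set
\[
W(z):=G_{Y,A}(z).
\]
If $W$ vanished almost everywhere, the measure $Y^*E(\cdot)A$ would be zero. Since $A$ and $Y$ have dense ranges, $\cH$ would then reduce $N$, and $S$ would be normal. So $W\ne0$ on a set of positive area, and one of two cases occurs.
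\begin{enumerate}
\item $\ker F(z)\cap\ker W(z)\ne\{0\}$ on a set of positive area.
\item There is a point $a$ at which the integrals defining $F$ and $W$ converge absolutely, $W(a)\ne0$, and $\ker F(a)\cap\ker W(a)=\{0\}$.
\end{enumerate}

\subsection{The First Case: Spectral Vectors}

The projection onto the joint kernel is the strong limit of $(I+n(F^*F+W^*W))^{-1}$, so it is measurable in $z$. Applying it to a suitable basis vector and normalizing, we get a bounded set $Z$ of positive area, and a measurable $u:Z\to\ell^2$ with $\norm u=1$ and $Fu=Wu=0$. For $\phi\in L^\infty(Z)$, define $x_\phi\in\cK$ by
\[
\ip{x_\phi}{\xi}=\int_Z\phi\,G_{\xi,A}\,u\;d^2z,\qquad\xi\in\cK .
\]
By \eqref{e:L1}, $\norm{x_\phi}\lesssim\norm\phi_\infty$. We have $Y^*x_\phi=\int\phi\,Wu\,d^2z=0$, so $x_\phi\in\cH$. Moreover, using \eqref{e:res} for the second equality,
\[
B^*x_\phi=-\int_Z\phi u\,d^2z,\qquad Nx_\phi=x_{z\phi}+A\int_Z\phi u\,d^2z .
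\]
Consequently, $Tx_\phi=x_{z\phi}$.

Choose $b$ so that $T-b$ is not onto. Any boundary point of the spectrum of $T$ will do. Take a density point $a\ne b$ of $Z$, and $r<\abs{a-b}/2$. There is a $\phi$ supported in $Z\cap D(a,r/2)$ with $\int\phi u\,d^2z\ne0$. Then $x_\phi\ne0$, and $\norm{(T-a)^jx_\phi}\lesssim(r/2)^j$. So $\cX_T(a,r)$ is nonzero. It is orthogonal to $\cX_{T^*}(\bar b,r)$, which is nonzero by Theorem~\ref{t:local}. Its closure is a nontrivial invariant subspace.

\subsection{The Second Case: A Bounded Point Evaluation}\label{s:bpe}

There is a vector $e\in\ell^2$ outside $F(a)(\ker W(a))$. Otherwise $F(a)$ would be onto, hence invertible, forcing $W(a)=0$. Define
\[
M(z)(u,c):=\bigl(F(z)u-ce,\;W(z)u\bigr),\qquad(u,c)\in\ell^2\oplus\mathbb C .
\]
The operator $M(a)$ is injective. It is a compact perturbation of $(u,c)\mapsto(u,0)$, so it has closed range. Thus it is bounded below by some $2\kappa>0$. By Lemma~\ref{l:cont}, we can fix $r$ so that, for every $m$ admissible for $D(a,r)$, the operator $M(z)$ is bounded below by $\kappa$ on a set of $m$-measure at least $3/4$.

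Let $x=Ae$, let $q$ be a scalar polynomial, and put $\xi=q(T)x$. There is a polynomial $g$ with values in $\cH$ such that $(T-z)g=\xi-q(z)x$. With $u=B^*g+qe$, identities \eqref{e:key} and \eqref{e:Y} become
\[
M(z)\bigl(u(z),q(z)\bigr)=\bigl(G_{B,\xi}(z),\,G_{Y,\xi}(z)\bigr)\qquad\text{a.e.},
\]
where we have used $Y^*g=0$. By \eqref{e:adm}, the right side has norm at most $C\norm\xi$ on a set of $m$-measure at least $3/4$, with $C$ independent of $q$ and $m$. So $m\{\abs q\le C\kappa^{-1}\norm\xi\}\ge1/2$, and Theorem~\ref{t:max} gives
\[
\abs{q(a)}\le C\kappa^{-1}\norm{q(T)x}\qquad\text{for all polynomials }q .
\]
It follows that $x$ is not in the closure of $\{q(T)x:q(a)=0\}$. This closure is therefore a proper invariant subspace. If it is zero, then $x$ is an eigenvector of $T$. In either event, Theorem~\ref{t:sub} is proved.

\section{Beyond the Trace Class}\label{s:beyond}

\subsection{Almost Every Coupling Constant}

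We prove Theorem~\ref{t:beyond}(1). We can take $1<p<2$, and $K=AB^*$ with $A,B\in\fS_{2p}$. First, for finite rank $X,Y$ and bounded $Z$,
\begin{equation}\label{e:Lp}
\Bigl(\int_Z\norm{G_{Y,X}}_p^p\,d^2z\Bigr)^{1/p}\le C_{Z,p}\norm X_{2p}\norm Y_{2p}.
\end{equation}
The part of the Cauchy integral over $\abs{t-z}>1$ clearly obeys this bound. For $n\ge0$, let $\chi=\chi_{n,z}=E(\{2^{-n-1}<\abs{t-z}\le2^{-n}\})$. The part over this annulus has $\fS_p$ norm at most $2^{n+1}\norm{\chi X}_{2p}\norm{\chi Y}_{2p}$. By Jensen's inequality, $\norm{\chi X}_{2p}^{2p}\le\operatorname{tr}\bigl(\chi(XX^*)^p\bigr)$, while $\int\chi_{n,z}\,d^2z\le\pi4^{-n}I$. By Cauchy--Schwarz, the annulus contributes $O(2^{n(1-2/p)})$ to the constant in \eqref{e:Lp}. This is summable.

So $G_{Y,X}$ extends by continuity to $X,Y\in\fS_{2p}$. Identity \eqref{e:key} persists for $T=N+\lambda K$ and polynomials $g$ with values in $\cH$, with $F_\lambda=I+\lambda G_{B,A}$ in place of $F$.

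Let $\det_2$ be the regularized determinant \cite[Chapter 9]{Simon}. For $X\in\fS_p$, Weyl's inequality gives $\log\abs{\det_2(I+X)}\le C\norm X_p^p$. If $I+X$ is invertible, and $u,v$ are unit vectors, then
\[
{\det}_2\bigl(I+X+\ip\cdot vu\bigr)={\det}_2(I+X)\bigl(1+\ip{(I+X)^{-1}u}{v}\bigr)e^{-\ip uv}.
\]
These two facts yield Carleman's inequality
\begin{equation}\label{e:carleman}
\log\norm{(I+X)^{-1}}\le C\bigl(1+\norm X_p^p\bigr)-\log\abs{{\det}_2(I+X)} .
\end{equation}
The function $\lambda\mapsto\det_2F_\lambda(z)$ is entire, and equals one at the origin. So the average of its log-modulus over $\abs\lambda<R$ is nonnegative, whence
\[
\int_{\abs\lambda<R}\bigl\lvert\log\abs{{\det}_2F_\lambda(z)}\bigr\rvert\,d^2\lambda\le C_R\norm{G_{B,A}(z)}_p^p .
\]
By \eqref{e:Lp}, \eqref{e:carleman} and Fubini's theorem, $\log^+\norm{F_\lambda^{-1}}$ is locally integrable in $z$, for almost every $\lambda$.

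Fix such a $\lambda$, and any disc, which we normalize to be $\mathbb D$. Let $h=(T-z)g$ and $\abs{z_0}\le1/4$. The function $\log\norm{B^*g}$ is subharmonic. Average it over $D(z_0,1/4)$, and use \eqref{e:key}, Jensen's inequality and \eqref{e:Lp}, to get
\[
\log\norm{B^*g(z_0)}\le C+\log\int_{\abs z<1/2}\norm{G_{B,h}}\,d^2z\le C'+\log\norm h_{H^2}.
\]
This is \eqref{e:local}. So \eqref{e:beta} holds on every disc. It extends from polynomials to functions analytic near the closed disc, and gives Bishop's property $(\beta)$: if $g_n$ are analytic on an open set and $(T-z)g_n\to0$ locally uniformly, then $g_n\to0$ locally uniformly. The same applies to $T^*$, for almost every $\lambda$. An operator is decomposable if it and its adjoint have property $(\beta)$ \cite[Theorem 2.5.19]{LN}. Finally, Lemma~\ref{l:reduce} gives the conclusion of Theorem~\ref{t:local} for $T$ and $T^*$, so the proof of Theorem~\ref{t:main} applies.

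\subsection{The Failure of Localization}

We prove Theorem~\ref{t:beyond}(2). For $p>1$, a perturbation that is small in $\fS_p$ can create eigenvectors all along a segment.

\begin{lemma}\label{l:tube}
Let $p>1$ and $\eta>0$, and let $\ell\subset\mathbb D$ be a compact segment. There are operators $J$ and $\Lambda$ on a Hilbert space such that $\Lambda$ is diagonal with eigenvalues in $\mathbb D$, $\norm{J-\Lambda}_p<\eta$, and $Jk(z)=zk(z)$ for an analytic, nowhere zero, vector function $k$ on a connected neighborhood of $\ell$.
\end{lemma}

\begin{proof}
After an affine change of variable, $\ell=[-s,s]$ with $s<2$, and it suffices to place the eigenvalues of $\Lambda$ close to $[-2,2]$. Let $L$ be a large integer, $\rho=1/L$, and $\tau=\operatorname{diag}(1,-1)$. On $\ell^2(\mathbb Z;\mathbb C^2)$, define
\begin{align*}
(N'f)_n&=(I+\rho\tau)f_{n-1}+(I-\rho\tau)f_{n+1},\\
(Jf)_n&=(I+\rho\epsilon_n\tau)f_{n-1}+(I-\rho\epsilon_n\tau)f_{n+1},
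\end{align*}
where $\epsilon_n=1$ for $n\le0$, and $\epsilon_n=-1$ for $n>0$.

We have $N'=\psi(U)\oplus\psi(U^*)$, where $U$ is the bilateral shift and $\psi(\zeta)=(1+\rho)\zeta+(1-\rho)\zeta^{-1}$. By the Weyl--von Neumann--Kuroda theorem \cite[\S X.2]{Kato}, a bounded self-adjoint operator has arbitrarily small self-adjoint $\fS_p$ perturbations that are diagonal. Apply this to $H$, where $U=e^{iH}$. It follows that $N'$ is arbitrarily close in $\fS_p$ to a diagonal operator with eigenvalues on $\psi(\partial\mathbb D)$. This ellipse is within $2\rho$ of $[-2,2]$.

Let the unitary $V$ act on $f_n$ as rotation through the angle $\alpha_n$, where $\alpha_n=0$ for $n\le0$, $\alpha_n=\pi n/(2L)$ for $0\le n\le L$, and $\alpha_n=\pi/2$ for $n\ge L$. Rotation through $\pi/2$ conjugates $\tau$ to $-\tau$. So $V^*N'V-J$ is block tridiagonal, its rows vanish unless $0\le n\le L$, and its blocks have norm $O(1/L)$. Hence $\norm{V^*N'V-J}_p\lesssim L^{1/p-1}$, which is small. This provides $\Lambda$.

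On the first coordinate of $\mathbb C^2$, the equation $Jf=zf$ is a three term recurrence. Read outwards, towards either end of $\mathbb Z$, its characteristic equation is $(1+\rho)\zeta^2-z\zeta+(1-\rho)=0$. For $z\in[-s,s]$ and $L$ large, the roots are complex conjugates, of modulus $\sqrt{(1-\rho)/(1+\rho)}<1$. So the solution with $f_0=1$ and $f_1=0$ decays exponentially in both directions, uniformly for $z$ near $[-s,s]$. Its entries are polynomials in $z$. This solution is $k(z)$.
\end{proof}

Let $(e_n)$ be the orthonormal eigenbasis of $N$. For a disc $D=D(a,r)$ with $\overline D\subset\mathbb D$, a basis vector $x$, and $\epsilon>0$, let $\mathcal U(D,x,\epsilon)$ be the set of $K\in\fS_p$ such that
\[
\sup_{z\in\overline D}\norm{(N+K-z)g(z)-x}<\epsilon\qquad\text{for some polynomial }g .
\]
This set is open. If $K$ belongs to it for all $x$ and $\epsilon$, then $\cX_{T^*}(\bar a,r)=\{0\}$, by Lemma~\ref{l:X}(4). By Lemma~\ref{l:X}(2), countably many discs suffice. The statement for $\cX_T$ follows by taking adjoints. So, by Baire's theorem, it remains to show that $\mathcal U(D,x,\epsilon)$ is dense.

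If $Ty=\zeta y$ with $\zeta\notin\overline D$, then $g=y/(\zeta-z)$ solves $(T-z)g=y$, and is a uniform limit of polynomials on $\overline D$. It is therefore enough to find a dense set of $K$ for which $x$ lies in the closed span of the eigenvectors of $N+K$ with eigenvalues outside $\overline D$.

Any element of $\fS_p$ can be approximated by a finite matrix $K_0$, acting on $\cH_0=\operatorname{span}(e_1,\dots,e_n)\ni x$, such that $N+K_0$ has a basis of unit eigenvectors $x_1,\dots,x_n$ in $\cH_0$. Call the eigenvalues $\lambda_i$. For each $i$ with $\lambda_i\in\overline D$, take a segment in $\mathbb D$ from $\lambda_i$ to a point outside $\overline D$, and let $J_i,\Lambda_i,k_i$ be given by Lemma~\ref{l:tube}.

The eigenvalues of $N$ are dense in $\mathbb D$. So there are mutually orthogonal subspaces $\cH_i\perp\cH_0$, spanned by basis vectors, on which $N$ is within $\eta$ in $\fS_p$ of a unitary copy of $\Lambda_i$. On $\cH_i$, replace $N$ by the corresponding copy of $J_i$. Then add the rank one operators $\eta\ip\cdot{v_i}x_i$, where $v_i=k_i(\lambda_i)/\norm{k_i(\lambda_i)}$. The resulting operator $T$ is within $3n\eta$ of $N+K_0$ in $\fS_p$. The analytic function
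\[
\widetilde k_i(z):=\eta\ip{k_i(z)}{v_i}\,x_i+(z-\lambda_i)k_i(z)
\]
satisfies $T\widetilde k_i(z)=z\widetilde k_i(z)$, and $\widetilde k_i(\lambda_i)$ is a nonzero multiple of $x_i$. Its domain is connected, and meets the complement of $\overline D$. By the identity theorem, $x_i$ lies in the closed span of the $\widetilde k_i(z)$ with $z\notin\overline D$. The remaining $x_i$ are already eigenvectors with eigenvalues outside $\overline D$. Since $x$ is a combination of the $x_i$, and $\eta$ is arbitrary, the proof is complete.

\end{document}
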